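\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\reals{{\mathbb R}}
\def\eps{{\varepsilon}}
\def\E{{\mathbb E}}
\def\tO{\widetilde O}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{How to Learn a Halfspace Online, Privately}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
How many mistakes does it take to learn an unknown halfspace over the grid $\{-X,\dots,X\}^d$ online, if the sequence of published hypotheses must be differentially private? Without privacy, Maass and Tur\'an showed that the answer is $\widetilde\Theta(d^2\log X)$, and that it is attained in polynomial time. With privacy, the best known bound is $\tO(d^3\log^{3/2}X/\eps)$. It takes exponential time, and it requires the examples to be independent of the published hypotheses.

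We show that, when the examples may depend on the published hypotheses, the answer is $\widetilde\Theta(d^{5/2}\log X/\eps)$, and that it is again attained in polynomial time. For halfspaces with a small margin $\rho$ the answer is $\widetilde\Theta(d^{3/2}\log(1/\rho)/\eps)$. So privacy costs a factor of $\sqrt d/\eps$, up to logarithms. The upper bounds come from a private cutting-plane method that stores cuts, consults them many times, and retires each one when its privacy budget runs out. The lower bounds hold for all learners, including improper and inefficient ones. If the adversary may also postpone the choice of the halfspace until the end, our method makes $\tO(d^3\log X/\eps)$ mistakes, which is within $\tO(\sqrt d)$ of optimal.
\end{abstract}

\section{Introduction}

A deployed classifier is usually corrected by the people on whom it errs. Each correction is somebody's personal data, and every later version of the classifier may carry traces of it. Moreover, the people who supply corrections have seen the earlier versions, so their examples can depend on what was published. We would like such a classifier to converge after few mistakes while protecting every individual, in the sense of \emph{differential privacy}~\cite{DMNS}.

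The interaction lasts $T$ rounds. In round $t$ the learner publishes a hypothesis $h_t$, and an adversary, who has seen $h_1,\dots,h_t$, supplies a labeled example. The learner makes a \emph{mistake} if $h_t$ mislabels this example. Privacy for adaptively chosen inputs is defined as follows.

\begin{definition}[\cite{DMNS,JRSS}]\label{def:dp}
Consider an adversary that supplies two inputs in one round of its choice, and a single input in every other round. In world $b\in\{0,1\}$ the learner receives input number $b$ of the two. Let $V_b$ consist of the adversary's coins and all the learner's outputs in world $b$. The learner is \emph{$(\eps,\delta)$-differentially private} if, for all such adversaries and all events $F$,
\[
\Pr[V_0\in F]\le e^{\eps}\Pr[V_1\in F]+\delta .
\]
\end{definition}

\begin{remark}
Privacy must hold for all inputs, whether or not a halfspace agrees with them. We assume throughout that $0<\eps\le1$, and that $\delta$ and the failure probability $\beta$ lie in $(0,1/2]$.
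\end{remark}

We study this model for the most basic family of classifiers.

\medskip
\setlength{\fboxsep}{10pt}
\noindent\fbox{\parbox{0.94\textwidth}{
{\bf The Private Online Halfspace Problem.}\\
Let $G=\{-X,\dots,X\}^d$, for an integer $X\ge1$. Design a learner with the following properties, for a bound $\mathcal M$ that is as small as possible.
\begin{enumerate}
\item {\bf Utility:} For every target halfspace, and every adversary whose examples are points of $G$ labeled by that halfspace, the learner makes at most $\mathcal M$ mistakes with probability at least $1-\beta$.
\item {\bf Privacy:} The learner satisfies Definition~\ref{def:dp}.
\end{enumerate}
}}
\medskip

In the \emph{margin version} of the problem the target is $p\mapsto\sign\ip{w}{p}$, and the examples are nonzero points $p\in\reals^d$ with $|\ip wp|\ge\rho\|w\|\|p\|$. A halfspace over the grid may have an exponentially small margin, so we need bounds that depend on $\log(1/\rho)$ rather than on $1/\rho$.

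As in learning from equivalence queries, the target is fixed before the interaction, and the adversary knows it. In Section~\ref{sec:late} we also treat adversaries that fix the target only at the end.

\subsection{Previous Work}

Without privacy, the optimal mistake bound of a class is its Littlestone dimension $D$~\cite{Lit}. Maass and Tur\'an~\cite{MT} showed that $D=\widetilde\Theta(d^2\log X)$ for halfspaces over a grid.\footnote{The tilde hides factors polylogarithmic in $d$, $T$, $1/\eps$, $1/\delta$, $1/\beta$, and in $\log X$ or $\log(1/\rho)$. In asymptotic bounds, $\log z$ stands for $\max\{1,\ln z\}$. Running times count arithmetic operations, square roots, and draws of Gaussian and Laplace variables.} Their learner passes each misclassified example to a cutting-plane method, such as that of Vaidya~\cite{Vai}, and runs in polynomial time.

Golowich and Livni~\cite{GL} proved that every class with finite $D$ can be learned privately online. For \emph{oblivious} adversaries, which fix all the examples in advance, Lyu~\cite{Lyu} obtained the bound $\tO(D^{9.5}/\eps)$. Asi et al.~\cite{AFKT} obtained $\tO(\log^{3/2}|\mathcal H|/\eps)$ for a finite class $\mathcal H$. For halfspaces this is $\tO(d^3\log^{3/2}X/\eps)$. Their algorithm enumerates the class, and its analysis relies on the adversary not knowing the current hypothesis. For adaptive adversaries, Li, Wang and Ye~\cite{LWY} gave a bound that is logarithmic in $T$ but doubly exponential in $D$; they allow the target to be chosen at the end. Bun and Fang~\cite{BF} gave an efficient private version of Winnow. It handles oblivious adversaries and makes $\tO(\rho^{-6}\eps^{-4})$ mistakes for an $\ell_1$-margin $\rho$, which is exponential in $d$ for general halfspaces.

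On the negative side, Sanyal~\cite{San} proved a lower bound of $\Omega((D/\eps)\log^{2/3}T)$ for every class with $D\ge2$, when $\delta$ is small and $T$ is large. Asi et al.~\cite{AFKT2} showed that adaptive adversaries are stronger than oblivious ones in private prediction from experts. For halfspaces we know of no lower bound that exceeds $D/\eps$ by a power of $d$.

The offline problem is better understood. Kaplan et al.~\cite{KMMST} and Ene et al.~\cite{ENNV} solve linear programs privately in polynomial time, violating polynomially many constraints. One of the reductions in~\cite{KMMST} runs the ellipsoid method and obtains each cut as a private point in the convex hull of the violated constraints. It is natural to try this online, with a fresh batch of mistakes for each cut. However, a private point in the convex hull requires $\Omega(d)$ inputs~\cite{BMNS}, so this route loses a factor of $d$ even with an optimal cutting-plane method.

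\subsection{Our Construction}

We give a polynomial-time learner, whose hypotheses are halfspaces, with mistake bound
\[
\tO\bigl(d^{5/2}\log X/\eps\bigr)\ \text{ on the grid},\qquad
\tO\bigl(d^{3/2}\log(1/\rho)/\eps\bigr)\ \text{ for margin }\rho
\]
(Theorem~\ref{thm:upper}). We prove that both bounds are optimal up to logarithmic factors, the second for $\rho\le(96d)^{-3}$ (Theorem~\ref{thm:lower}). The first bound improves on that of~\cite{AFKT} even for oblivious adversaries and unlimited running time.

Each mistake gives a \emph{cut}, that is, a halfspace in the space of weight vectors that contains the target and has the current vector on its boundary. The learner collects cuts in batches of size $\tO(\sqrt d/\eps)$. One batch is too small to be summarized by a single private cut, so we keep the cuts in a pool. The second-moment matrix of the pool defines a metric, and each new batch moves the current vector by a Newton step in this metric. This scheme is related to the analytic-center method of Atkinson and Vaidya~\cite{AV} and to the second-order perceptron~\cite{CCG}. As in those methods and in~\cite{Vai}, progress is measured by a log-determinant.

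A stored cut takes part in about $d$ later computations. Ordinary composition would therefore cost a second factor of $\sqrt d$. We avoid it by charging each cut only for what it contributes, as in the individual privacy accounting of Feldman and Zrnic~\cite{FZ}, and by retiring a cut when its budget is spent. The metric is updated one direction at a time, and a rank argument shows that the average cut spends only a logarithmic budget.

\medskip
\noindent{\bf Retiring cuts safely.}
The adversary influences which cuts are retired, so we need an analysis in which no retirement does harm. We use a potential with a nonnegative term for each cut. The remaining danger is the noise in the Newton steps, which is multiplied by the distance to the target. A small systematic error in these steps would ruin the bound. We compute them so that their error is, up to a negligible term, a centered Gaussian. The errors then form a martingale and largely cancel.

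\medskip
\noindent{\bf The lower bound.}
We encode $\widetilde\Omega(d^2\log X)$ secret vectors in one halfspace and test them one after the other. A test presents either a noisy copy of the secret, labeled positive, or a decoy, labeled negative. The decoy is drawn from the conditional distribution of a noisy copy, given what has been published. The learner's hypotheses can therefore hardly tell the two apart. A fingerprinting argument~\cite{BUV,DSSUV} shows that the decoys are indeed negative examples for the first $\Omega(\sqrt d/\eps)$ tests.

\section{Preliminaries}

We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, and $\preceq$ for the semidefinite order.

\subsection{The sparse vector technique}

As in~\cite{AFKT,BF}, we use the algorithm {\sf AboveThreshold} to decide when enough mistakes have accumulated.

\begin{theorem}[{\cite[Theorems 3.23 and 3.24]{DR}}]\label{thm:svt}
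There is an $(\eps/2,0)$-differentially private algorithm that, given a threshold $\tau$, reads up to $T$ bits and decides after each of them whether to stop. For $\beta'>0$ put $\alpha=\frac{16}{\eps}\ln\frac{2T}{\beta'}$. With probability at least $1-\beta'$, the sum of the bits read so far is at most $\tau+\alpha$ whenever it continues, and is at least $\tau-\alpha$ if it stops.
\end{theorem}

The accuracy guarantee depends only on the magnitudes of the noise variables, so it holds for adaptively chosen bits.

\subsection{From halfspaces to cutting planes}

In the \emph{feasibility problem} with radius $r$, a ball $\mathcal B$ of radius $r$ is hidden inside the unit ball of $\reals^d$. In round $t$ the algorithm publishes a point $x_t$, and receives a vector $a_t$ such that
\[
\ip{a_t}{y-x_t}\ge0\qquad\text{for all }y\in\mathcal B .
\]
A nonzero reply is a \emph{cut}. The goal is to receive few cuts, and to be private with respect to the replies.

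\begin{lemma}\label{lem:reduce}
Learning with margin $\rho$ reduces to the feasibility problem in $\reals^d$ with $r=\rho/2$. Learning over $G$ reduces to it in $\reals^{d+1}$ with $r=\frac12(\sqrt{d+1}\,X)^{-(d+3)}$. Both reductions preserve privacy, and mistakes correspond to cuts.
\end{lemma}

\begin{proof}
Let $\|w\|=1$, and let $\mathcal B$ be the ball of radius $\rho/2$ around $w/2$. Publish the hypothesis $\sign\ip{x_t}{\cdot}$. Given an example $p$ with label $\chi\in\{\pm1\}$, reply $\chi p$ if it is mislabeled, and $0$ otherwise. In the first case $\ip{\chi p}{x_t}\le0\le\ip{\chi p}{y}$ for all $y\in\mathcal B$. The reply depends only on the example and on $x_t$, so privacy is preserved.

For the grid, map $p$ to $(p,1)$, and let $\chi_p$ be its label. Since $G$ is finite, the system $\chi_p\ip{w}{(p,1)}\ge1$, $p\in G$, is feasible. Its matrix has rank $d+1$, so the feasible region has a vertex. By Cramer's rule and Hadamard's inequality, the coordinates of this vertex are at most $(\sqrt{d+1}\,X)^{d+1}$ in absolute value. Hence the margin is at least $(\sqrt{d+1}\,X)^{-(d+3)}$.
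\end{proof}

This determinant estimate is classical; see~\cite{MT}. Kaplan, Sharir and Stemmer~\cite{KSS} use an estimate of the same kind to bound the volume of the region that a private algorithm has to reach.

\section{A private cutting-plane method}\label{sec:alg}

Let $c_0,c_1,c_2$ be sufficiently large absolute constants, chosen in this order. Put
\begin{gather*}
\Gamma=2^{14},\qquad \omega=\frac1{48\Gamma},\qquad K=\lceil c_0d\ln(2d)\rceil,\qquad \ell=\lceil16\ln K\rceil,\qquad Q=\frac{32\ell}{\omega},\\
L=\lfloor\log_2(1/r)\rfloor+1,\qquad \lambda=\ln\frac{2dL}{\beta},\qquad \sigma=(c_1K\lambda)^{-1/2},\\
B=\Bigl\lceil\frac{c_2}{\eps}\Bigl(\sqrt{K\ell\lambda\ln(1/\delta)}+\ln\frac T\beta\Bigr)\Bigr\rceil,\qquad \eta=\frac\omega B .
\end{gather*}
Here $B$ is the batch size, $\eta$ is the weight of a cut, and $\sigma$ is the noise level. We choose $c_0$ so that
\begin{equation}\label{eq:K}
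K\omega\ge24\,d\ln(8K).
\end{equation}
In particular $K\ge\ell d$.

The algorithm runs in at most $L$ \emph{phases}. Each phase receives an ellipsoid, initially the unit ball, and returns a smaller one. We describe a phase in affine coordinates in which its input ellipsoid is the unit ball.

\paragraph*{The state.}
The algorithm keeps a point $x$, an invertible matrix $W$, and a pool $P$ of cuts. At the start of a phase $x=0$, $W=I$ and $P=\emptyset$. A cut $j$ consists of its vector $a_j$ and the point $x_j$ that was published when it was received. On arrival, $a_j$ is scaled by a positive factor so that $\|Wa_j\|=1$. In terms of the current state, define
\[
b_j=Wa_j,\qquad u_j=\ip{a_j}{x-x_j},\qquad H=I+\eta\sum_{j\in P}a_ja_j^{\top},\qquad
M=WHW^{\top}=WW^{\top}+\eta\sum_{j\in P}b_jb_j^{\top}.
\]
The algorithm also keeps a private estimate $\widehat M$ of $M$, initially $I$. The purpose of $W$ is to keep $M$ within constant factors of the identity.

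\paragraph*{The steps.}
A phase consists of steps $i=1,2,\dots$. A step performs the first applicable action below, then retires cuts, and then updates $\widehat M$.
\begin{enumerate}
\item \emph{Contraction.} If $v^\top\widehat Mv>3$ for some unit vector $v$, set $W\leftarrow(I-(1-2^{-1/2})vv^\top)W$.
\item \emph{Expansion.} If $v^\top\widehat Mv<1/3$ for some unit vector $v$, set $W\leftarrow(I+(2^{1/2}-1)vv^\top)W$.
\item \emph{Move.} If the phase has made fewer than $K$ moves, make a move.
\end{enumerate}
If no action applies, the phase ends and returns the ellipsoid $\{x+W^\top z:\|z\|\le2K\}$. The vector $v$ is found from $\widehat M$ by symmetric Gaussian elimination. Only moves consume rounds.

\paragraph*{Making a move.}
Publish $x$ in every round until a fresh copy of {\sf AboveThreshold} stops. It has threshold $2B$, and it is fed the bit that says whether the reply is nonzero. The cuts received in these rounds form the \emph{batch} $J$. Let $g=2\Gamma\eta\sum_{j\in J}b_j$. Starting from $\Delta_0=0$, compute
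\begin{equation}\label{eq:iter}
\Delta_{m+1}=\Delta_m+\tfrac14\bigl(g-M\Delta_m+\zeta_m\bigr),\qquad m=0,\dots,\ell-1,
\end{equation}
where the $\zeta_m\sim N(0,\sigma^2I)$ are independent. Here $M$ does not yet include the batch. Then set $x\leftarrow x+W^\top\Delta_\ell$ and add $J$ to $P$.

\paragraph*{Retiring cuts.}
Let $i^-$ be $i$ minus the largest power of two that divides $i$. Let $P_i$ and $b_j(i)$ denote the pool and the vector $b_j$ at the end of step $i$, with $P_0=\emptyset$. Each cut has two counters, initially zero. In a move, every cut that was already in the pool adds $\sum_{m<\ell}\ip{b_j}{\Delta_m}^2$ to its first counter. After the action of step $i$, every cut of $P_{i^-}$ that is still in the pool adds $\|b_j(i)-b_j(i^-)\|^2$ to its second counter. Then a cut is permanently removed from the pool if
\begin{center}
(R1) $|u_j|>\Gamma/2$,\qquad or (R2) $\|b_j\|>5$,\qquad or (R3) one of its counters exceeds $Q$.
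\end{center}

\paragraph*{Estimating $M$.}
We use the binary tree mechanism~\cite{DNPR,CSS}. Let $\psi_j(i)=b_j(i)b_j(i)^\top$ if $j\in P_i$, and $\psi_j(i)=0$ otherwise. At the end of step $i$ compute
\begin{equation}\label{eq:tree}
A_i=\eta\sum_j\bigl(\psi_j(i)-\psi_j(i^-)\bigr)+Z_i ,
\end{equation}
where $Z_i$ is symmetric, with independent $N(0,\sigma^2)$ entries on and above the diagonal. Set $\widehat M=WW^\top+A_i+A_{i^-}+A_{(i^-)^-}+\cdots$, summing over the positive indices. The sum telescopes, so $\widehat M-M=Z_i+Z_{i^-}+\cdots$.

\medskip
Finally, the algorithm \emph{aborts} if some $\|\Delta_m\|$ exceeds $1$, if a phase is about to perform more than $2K$ steps, or if phase $L$ ends. From then on it publishes a fixed point and ignores the replies. Since a phase has at most $2K$ steps, $\widehat M-M$ is a sum of at most $\ell$ noise matrices, and each step belongs to at most $\ell$ of the intervals $(i^-,i]$.

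\subsection{Privacy analysis}

The \emph{transcript} consists of the decisions of {\sf AboveThreshold}, the vectors $g-M\Delta_m+\zeta_m$, and the matrices $A_i$. It determines $x$, $W$, the vectors $\Delta_m$ and all the outputs. Each of its vectors and matrices is the sum of a term determined by the earlier transcript, one \emph{contribution} from each reply, and Gaussian noise. The contribution of a reply depends only on that reply and on the earlier transcript. This is because the same is true of its counters and of the rules (R1)--(R3).

\begin{lemma}\label{lem:budget}
For every reply and every transcript, the squared Euclidean and Frobenius norms of the contributions of the reply sum to at most $c_3\ell\eta^2$, where $c_3$ depends only on $\Gamma$.
\end{lemma}

\begin{proof}
A zero reply contributes nothing, and a cut $j$ contributes in one phase only. While it is in the batch, it contributes $2\Gamma\eta b_j$ to each of $\ell$ vectors, for a total of $4\Gamma^2\eta^2\ell$.

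In later moves it contributes $-\eta\ip{b_j}{\Delta_m}b_j$, with $\|b_j\|\le5$ and $\|\Delta_m\|\le1$. Its first counter is at most $Q$ before its last move, and grows by at most $25\ell$ in that move. The total is at most $25\eta^2(Q+25\ell)$.

Now consider~\eqref{eq:tree}. If $j$ belongs to both $P_i$ and $P_{i^-}$, then $\|\psi_j(i)-\psi_j(i^-)\|_F\le10\|b_j(i)-b_j(i^-)\|$. The second counter is still at most $Q$ after the last such step, so these steps give at most $100\eta^2Q$. If $j$ belongs to exactly one of the two pools, then $(i^-,i]$ contains the step in which $j$ arrived or the step in which it was retired. There are at most $2\ell$ such $i$, and each gives at most $625\eta^2$.
\end{proof}

\begin{lemma}\label{lem:private}
The algorithm is $(\eps,\delta)$-differentially private.
\end{lemma}

\begin{proof}
Fix the coins of the adversary. Its replies are then functions of the earlier transcript. For any given transcript, the two worlds have the same replies in all rounds but one. The density of the transcript is a product, with one factor for each copy of {\sf AboveThreshold} and one for each Gaussian vector or matrix.

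Only one copy of {\sf AboveThreshold} reads the special round, and it changes the log-likelihood ratio by at most $\eps/2$. For the $k$th Gaussian factor, let $\sigma D_k$ be the difference between its means in the two worlds (for a matrix, take the entries on and above the diagonal). The vector $D_k$ is determined by the earlier transcript, and only the two special replies contribute to it. By Lemma~\ref{lem:budget} and the choice of $B$, we always have
\[
\sum_k\|D_k\|^2\le\frac{4c_3\ell\eta^2}{\sigma^2}\le\gamma^2:=\frac{\eps^2}{16\ln(1/\delta)} .
\]
In world $0$ the Gaussian factors add $\sum_k(\ip{\xi_k}{D_k}+\|D_k\|^2/2)$ to the log-likelihood ratio, where the $\xi_k$ are fresh standard Gaussian vectors. We have $\gamma^2/2\le\eps/8$. The exponential martingale bound gives
\[
\Pr\Bigl[\sum_k\ip{\xi_k}{D_k}>\frac{3\eps}8\Bigr]\le\exp\Bigl(-\frac{9\eps^2}{128\gamma^2}\Bigr)\le\delta .
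\]
So the log-likelihood ratio exceeds $\eps$ with probability at most $\delta$, which implies the lemma.
\end{proof}

\subsection{Utility analysis}

Call a run \emph{typical} if the following hold in all phases.
\begin{enumerate}
\item[(a)] Every batch has at most $3B$ cuts, and every completed batch has at least $B$.
\item[(b)] $\|\widehat M-M\|\le1/12$ at the end of every step.
\item[(c)] Every noise vector $\zeta_m$ has norm at most $1/8$.
\end{enumerate}
A run is typical with probability at least $1-\beta/2$. Indeed, (a) follows from Theorem~\ref{thm:svt} with $\beta'=\beta/(4T)$. For (b), a symmetric matrix whose entries on and above the diagonal are independent centered Gaussians of variance at most $\ell\sigma^2$ has norm $O(\sigma\sqrt\ell(\sqrt d+s))$, except with probability $4e^{-s^2}$~\cite[Corollary 4.4.8]{Ver}. For (c), $\|\zeta_m\|\le\sigma(\sqrt d+s)$ except with probability $e^{-s^2/2}$. Take $s^2=\Theta(\lambda)$ and apply a union bound. Since $K\ge\ell d$, both norms are small enough when $c_1$ is large.

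The next four lemmas concern one phase of a typical run. We write $N$ for the number of cuts that have entered the pool so far in this phase. By (a), each move increases $\eta N$ by an amount between $\omega$ and $3\omega$.

\begin{lemma}\label{lem:frame}
At all times $M\preceq8I$. At the start of each move, and at the end of the phase, $\frac14I\preceq M\preceq4I$. The number of contractions and expansions is at most $6\eta N$. The algorithm does not abort during the phase.
\end{lemma}

\begin{proof}
The second claim follows from (b). An expansion starts with $M\preceq4I$, again by (b), and at most doubles $\|M\|$. A move increases $\|M\|$ by at most $3\omega\le1$. Contractions and retirements do not increase $\|M\|$. This proves the first claim.

For the third claim we use the function $\Psi=\tr M-\ln\det M-d$ of Byrd and Nocedal~\cite{BN}. It is nonnegative, and initially zero. A contraction has $v^\top Mv\ge2$ and changes $\Psi$ by $-\frac12v^\top Mv+\ln2$. An expansion has $v^\top Mv\le\frac12$ and changes $\Psi$ by $v^\top Mv-\ln2$. Each of these changes is at most $-1/6$. Insertions and retirements increase $\tr M$ by at most $\eta N$ in total. Their total effect on $\ln\det M$ is the current value of $\ln\det H$, which is nonnegative. So they increase $\Psi$ by at most $\eta N$, and the third claim follows.

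Since $6\eta N\le18K\omega<K$, the phase has fewer than $2K$ steps. In~\eqref{eq:iter} we have $\|g\|\le6\Gamma\omega=\frac18$ and $\|I-M/4\|\le\frac{15}{16}$. Hence $\|\Delta_{m+1}\|\le\frac{15}{16}\|\Delta_m\|+\frac1{16}$, and so $\|\Delta_m\|\le1$ for all $m$.
\end{proof}

\begin{lemma}\label{lem:retire}
At most $3N/8$ cuts are retired by (R2) and (R3).
\end{lemma}

\begin{proof}
The quantity $\|b_j\|^2$ starts at $1$. It grows only in expansions, where it grows by $\ip{b_j}v^2$. An expansion has $\sum_{j\in P}\ip{b_j}v^2\le1/(2\eta)$, so the total growth over all cuts is at most $3N$. Thus (R2) retires at most $3N/24=N/8$ cuts.

A move adds at most $\sum_{m<\ell}\Delta_m^\top M\Delta_m/\eta\le4\ell/\eta$ to the sum of the first counters. There are at most $\eta N/\omega$ moves, so this sum is at most $4\ell N/\omega=QN/8$.

For the second counters, fix a step $i$. Let $n_i$ be the number of contractions and expansions in $(i^-,i]$, and let $\Pi$ be the orthogonal projection onto the span of their vectors $v$. Each of these actions changes every $b_j$ by a multiple of its vector $v$. Therefore
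\[
\|b_j(i)-b_j(i^-)\|^2=\|\Pi b_j(i)-\Pi b_j(i^-)\|^2\le2\|\Pi b_j(i)\|^2+2\|\Pi b_j(i^-)\|^2 .
\]
At both times $\eta\sum_{j\in P}\|\Pi b_j\|^2\le\tr(\Pi M)\le8n_i$. So step $i$ adds at most $32n_i/\eta$ to the second counters. Since $\sum_in_i\le6\ell\eta N$, they sum to at most $192\ell N\le QN/8$. Hence each kind of counter exceeds $Q$ for at most $N/8$ cuts.
\end{proof}

We now follow a point $y$ of the unit ball that satisfies all the cuts of the phase. Put
\[
z=W^{-\top}(y-x),\qquad u_j^*=\ip{a_j}{y-x_j}\ge0,\qquad\text{so that}\qquad u_j^*-u_j=\ip{b_j}z .
\]
Unrolling~\eqref{eq:iter}, we see that every move satisfies
\begin{equation}\label{eq:resid}
g-M\Delta_\ell=(I-M/4)^\ell g-e,\qquad\text{where}\quad e=\sum_{m<\ell}(I-M/4)^{\ell-1-m}(M/4)\,\zeta_m .
\end{equation}
No cut is retired during the iteration, so $M$ is determined before the $\zeta_m$ are drawn. Conditioned on the past, $e$ is therefore a centered Gaussian vector. If $\frac14I\preceq M\preceq4I$ then its covariance is at most $\sigma^2I$, because $\sum_{m\ge0}\alpha^2(1-\alpha)^{2m}\le1$ for $0<\alpha\le1$.

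Let $z_k$ be the value of $z$ at the start of the $k$th move, and let $e_k$ be the vector $e$ of that move. Say that $y$ is \emph{safe} in the phase if, for every $n\le K$,
\begin{equation}\label{eq:safe}
\|z_1\|,\dots,\|z_n\|\le2K\quad\Longrightarrow\quad\Bigl|\sum_{k\le n}\ip{e_k}{z_k}\Bigr|\le K/2 .
\end{equation}
The next lemma is the heart of the analysis.

\begin{lemma}\label{lem:potential}
If $y$ is safe, then $\|z\|\le2K$ at the start of each move and at the end of the phase. Moreover, if the phase ends, then (R1) has retired at most $N/8$ cuts.
\end{lemma}

\begin{proof}
Define
\[
E_j=\tfrac12u_j^2+(\Gamma-u_j)u_j^*,\qquad \Phi=\tfrac12\|y-x\|^2+\eta\sum_jE_j .
\]
The sum is over all the cuts that have entered the pool, and a retired cut keeps the value of $E_j$ that it had when it was retired. A move changes $u_j$ by at most $5$, so $|u_j|\le\Gamma$ up to the retirement of $j$. Hence $E_j\ge\frac12u_j^2\ge0$. Initially $\Phi\le\frac12$, and only moves change $\Phi$.

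\smallskip\noindent\emph{A small potential implies a small distance.}
Suppose that $\Phi\le4K$ at the start of a move or at the end of the phase. Every cut in the pool has $|u_j|\le\Gamma/2$, and thus $E_j\ge\Gamma u_j^*/2$. So
\[
\eta\sum_{j\in P}|\ip{b_j}z|\le\eta\sum_{j\in P}\bigl(u_j^*+|u_j|\bigr)\le\frac{8K}\Gamma+\frac{3K\omega\Gamma}2\le\frac K{20}.
\]
Since $\|b_j\|\le5$, we get
\[
\tfrac14\|z\|^2\le z^\top Mz=\|y-x\|^2+\eta\sum_{j\in P}\ip{b_j}z^2\le8K+\tfrac14K\|z\| .
\]
As $K\ge16$, this gives $\|z\|\le2K$.

\smallskip\noindent\emph{The effect of a move.}
Suppose that $\|z\|\le2K$ at the start of a move, and write $\Delta=\Delta_\ell$. For a cut already in the pool, $E_j$ changes by $-\ip{b_j}\Delta\ip{b_j}z+\frac12\ip{b_j}\Delta^2$. The term $\frac12\|y-x\|^2$ changes by $-z^\top WW^\top\Delta+\frac12\Delta^\top WW^\top\Delta$. Together these change $\Phi$ by
\[
-z^\top M\Delta+\tfrac12\Delta^\top M\Delta\le-z^\top M\Delta+2 .
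\]
A cut of the new batch has $u_j^*=\ip{b_j}z\ge0$, and after the move it has $|u_j|\le1$. So it enters with $E_j\le\frac12+2\Gamma\ip{b_j}z$, and the batch adds at most $\frac32\omega+\ip gz$ to $\Phi$. By~\eqref{eq:resid}, the total increase is at most
\[
2+\tfrac32\omega+\ip{g-M\Delta}z\le2+\tfrac32\omega+\bigl(\tfrac{15}{16}\bigr)^\ell\cdot\tfrac18\cdot2K-\ip ez\le3-\ip ez .
\]

By induction on the moves and by~\eqref{eq:safe}, we have $\Phi\le\frac12+3K+\frac K2\le4K$ throughout. This proves the first claim.

A cut retired by (R1) has $E_j\ge\Gamma^2/8$, so there are at most $32K/(\eta\Gamma^2)$ such cuts. At the end of the phase $K\le\eta N/\omega$, and this number is at most $1536N/\Gamma\le N/8$.
\end{proof}

\begin{lemma}\label{lem:phase}
If $y$ is safe and the phase ends, then the returned ellipsoid contains $y$, and its volume is at most $2^{-d}$ times the volume of the input ellipsoid.
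\end{lemma}

\begin{proof}
Containment is the bound $\|z\|\le2K$. By Lemmas~\ref{lem:retire} and~\ref{lem:potential}, the final pool has at least $N/2$ cuts. List them in order of arrival, and let $H_{<j}=I+\eta\sum a_{j'}a_{j'}^\top$, summing over the cuts $j'$ that precede $j$ in this list. All of these were in the pool just after the batch of $j$ was inserted. At that time $M\preceq5I$ and $\|b_j\|=1$. Hence $a_j^\top H_{<j}^{-1}a_j\ge1/5$. By the matrix determinant lemma, the final matrix $H$ satisfies
\[
\ln\det H=\sum_{j\in P}\ln\bigl(1+\eta\,a_j^\top H_{<j}^{-1}a_j\bigr)\ge\frac N2\cdot\frac\eta6\ge\frac{K\omega}{12}.
\]
Since $\det M\le4^d$, we get $|\det W|\le2^de^{-K\omega/24}$. The ratio of the volumes is $(2K)^d|\det W|$, which is at most $2^{-d}$ by~\eqref{eq:K}.
\end{proof}

We can now state and prove our upper bound.

\begin{theorem}\label{thm:upper}
There is a polynomial-time $(\eps,\delta)$-differentially private algorithm for the feasibility problem that, with probability at least $1-\beta$, receives
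\[
O\left(\frac{d\log d\,\log(1/r)}{\eps}\left(\log d\,\sqrt{d\,\log\frac1\delta\,\log\frac{d\log(1/r)}\beta}+\log\frac T\beta\right)\right)
\]
cuts. Consequently, halfspaces can be learned privately online, in polynomial time, with $\tO(d^{5/2}\log X/\eps)$ mistakes over $G$, and with $\tO(d^{3/2}\log(1/\rho)/\eps)$ mistakes for margin $\rho$.
\end{theorem}

\begin{proof}
Privacy is Lemma~\ref{lem:private}. There are at most $2KL$ steps, and each takes polynomial time.

Let $Y$ be the set of the $2d$ endpoints of the axis-parallel diameters of $\mathcal B$. Fix $y\in Y$ and a phase. Let $\chi_k=\ip{e_k}{z_k}$ if the $k$th move reaches the iteration~\eqref{eq:iter} with $\frac14I\preceq M\preceq4I$ and $\|z_k\|\le2K$, and let $\chi_k=0$ otherwise. The point $y$ is fixed in advance, so, conditioned on the past, $\chi_k$ is a centered Gaussian of variance at most $4K^2\sigma^2$. By the maximal form of the exponential martingale bound, some partial sum of the $\chi_k$ exceeds $K/2$ in absolute value with probability at most
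\[
2\exp\Bigl(-\frac{K^2/4}{8K^3\sigma^2}\Bigr)=2e^{-c_1\lambda/32}\le\frac\beta{4dL}.
\]
So, with probability at least $1-\beta$, the run is typical and all the points of $Y$ are safe in all phases.

In that case Lemma~\ref{lem:phase} shows, by induction, that the ellipsoid returned by phase $n$ contains $Y$ and has at most $2^{-dn}$ times the volume of the unit ball. Write this ellipsoid as a translate of the image of the unit ball under a matrix $C$. Since it contains $Y$, each column of $C^{-1}$ has norm at most $1/r$. Hadamard's inequality gives $|\det C|\ge r^d$. Hence $n\le\log_2(1/r)$, and phase $L$ never ends. So the algorithm never aborts, and it receives at most $3BKL$ cuts. The bounds for halfspaces follow from Lemma~\ref{lem:reduce}.
\end{proof}

\section{Handling a target chosen at the end}\label{sec:late}

Suppose now, as in~\cite{LWY}, that the adversary promises only that some ball of radius $r$ will satisfy all the cuts when the interaction is over. The ball may then depend on the noise, so we need all points to be safe at once. We use the following bound.

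\begin{theorem}[Abbasi-Yadkori, P\'al and Szepesv\'ari {\cite[Theorem 1]{APS}}]\label{thm:self}
Let $v_1,v_2,\dots$ be predictable vectors, and let $\xi_1,\xi_2,\dots$ be real random variables, each of which is $N(0,\sigma^2)$ conditioned on the past. Put $V_n=I+\sum_{k\le n}v_kv_k^\top$. With probability at least $1-\beta'$, for all $n$ and all vectors $p$,
\[
\Bigl|\sum_{k\le n}\xi_k\ip{v_k}p\Bigr|^2\le\sigma^2\,p^\top V_np\,\bigl(\ln\det V_n+2\ln(1/\beta')\bigr).
\]
\end{theorem}

\begin{theorem}\label{thm:late}
Run the algorithm of Section~\ref{sec:alg} with $\lambda+K$ in place of $\lambda$. It remains $(\eps,\delta)$-differentially private, and with probability at least $1-\beta$ it receives $\tO(d^2\log(1/r)/\eps)$ cuts, even if the ball is chosen at the end. For halfspaces over $G$ this is $\tO(d^3\log X/\eps)$ mistakes.
\end{theorem}

\begin{proof}
Only the proof of safety changes. Fix a phase, and let $W_k$, $H_k$ and $x^{(k)}$ be the values of $W$, $H$ and $x$ at the start of its $k$th move. Then $z_k=F_k(y,1)$, where $F_k=W_k^{-\top}[\,I\mid-x^{(k)}]$ does not depend on $y$. Put $V=I+\sum_kF_k^\top F_k$, summing over all the moves.

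We claim that $\ln\det V\le4K$ in a typical run. Let $\bar H=I+\eta\sum_ja_ja_j^\top$, summing over all the cuts that enter the pool. Just before its batch is inserted, each cut has $a_j^\top H^{-1}a_j\le4$. By the matrix determinant lemma, $\ln\det\bar H\le4\eta N\le K$. Also $W_k^{-1}W_k^{-\top}\preceq4H_k\preceq4\bar H$, so the upper left $d\times d$ block of $V$ is at most $5K\bar H$. Each move has length at most $2$, and there are fewer than $K$ contractions. So $\|x^{(k)}\|\le2K$ and $\|W_k^{-1}\|^2\le2^K$, and the last diagonal entry of $V$ is at most $1+4K^32^K$. Fischer's inequality and~\eqref{eq:K} give
\[
\ln\det V\le d\ln(5K)+K+\ln(1+4K^32^K)\le4K .
\]

Set $e_k=0$ unless $\frac14I\preceq M\preceq4I$ in the $k$th move. Then $e_k=C_k\xi^{(k)}$, where $C_k$ is predictable, $\|C_k\|\le1$, and $\xi^{(k)}\sim N(0,\sigma^2I)$ given the past. Apply Theorem~\ref{thm:self} to the columns of the matrices $F_k^\top C_k$, with $\beta'=\beta/(2L)$ and $p=(y,1)$. For every $y$ in the unit ball that satisfies the premise of~\eqref{eq:safe}, we obtain
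\[
\Bigl|\sum_{k\le n}\ip{e_k}{z_k}\Bigr|^2\le\frac{(2+4K^3)(4K+2\lambda)}{c_1K(\lambda+K)}\le\frac{K^2}4 .
\]
So all these points are safe, and the proof of Theorem~\ref{thm:upper} goes through with $B=\tO(d/\eps)$.
\end{proof}

\section{A matching lower bound via fingerprinting}

In this section the hypotheses may be arbitrary functions, and the running time is unrestricted. Our adversary fixes the target in advance, and it chooses the example of round $t$ without looking at $h_t$. The lower bound therefore also holds in the model of~\cite{LWY}. The rest of the section proves the following theorem.

\begin{theorem}\label{thm:lower}
There is an absolute constant $c>0$ such that the following holds for $d\ge1/c$, $e^{-cd}\le\eps\le1$ and $\delta\le\eps/\sqrt d$. For every $(\eps,\delta)$-differentially private learner there are a target and an adversary for which the expected number of mistakes is
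\begin{enumerate}
\item[(i)] $\displaystyle\Omega\Bigl(\frac{d^{5/2}\log X}{\eps\,\log d\,\log(d\log X/\eps)}\Bigr)$ over $G$, if $T\ge d^4\log_2(2X+1)/\eps$;
\item[(ii)] $\displaystyle\Omega\Bigl(\frac{d^{3/2}\log(1/\rho)}{\eps\,\log d\,\log(d\log(1/\rho)/\eps)}\Bigr)$ for margin $\rho\le(96d)^{-3}$, if $T\ge d^3\log_2(1/\rho)/\eps$.
\end{enumerate}
\end{theorem}

\subsection{The adversary}

The notation of this section is independent of that of Section~\ref{sec:alg}. Let $k\in[d/3,d]$ and $S\ge1$ be integers, to be chosen later, and put
\[
\kappa=96k,\qquad R=\lceil k^2/\eps\rceil,\qquad n=2^{-12}\frac{\sqrt k}\eps,\qquad
m=\max\Bigl\{1,\Bigl\lfloor\frac k{4608\ln(32SkR^2)}\Bigr\rfloor\Bigr\}.
\]
If $c$ is small enough then $k$ is large, $1\le n\le R$, and $(\ln R)/k$ is as small as we wish.

For now an example is a pair $(u,\theta)$, where $u\in\{\pm1\}^k$ and $\theta$ is an integer with $|\theta|\le\kappa^{S+1}$. Its label is the sign of $\ip wu-\theta$. We restrict the hypotheses to this finite set of examples.

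There are $S$ \emph{levels} $s=S-1,\dots,0$, in this order. Each level has $m$ \emph{stages}, and each stage lasts $R$ rounds. Stage $i$ of level $s$ has a secret $\mu_{s,i}$. The secrets are independent and uniform in $[-1,1]^k$, and the target is
\[
w=\sum_{s,i}\kappa^s\mu_{s,i},\qquad\text{so that}\quad\|w\|_\infty\le\kappa^S .
\]
In most rounds the adversary presents the \emph{filler} $((1,\dots,1),-\kappa^{S+1})$, which is positive for every $w$. Hiding informative examples among fillers, in consecutive stages, is also a feature of the lower bound in~\cite{San}.

Consider a stage of level $s$ with secret $\mu$. Let $\bar w$ be the part of $w$ that comes from the earlier stages, and for $u\in\{\pm1\}^k$ define the example
\[
p(u)=\bigl(u,\ \lfloor\ip{\bar w}u+\kappa^sk/6\rfloor\bigr).
\]
Given $\mu$, draw independent \emph{samples} $z_0,z_1,\dots,z_R\in\{\pm1\}^k$, each with independent coordinates and mean $\mu$. In round $t=1,\dots,R$ of the stage the adversary tosses a fresh three-sided coin.
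\begin{itemize}
\item With probability $1-n/R$ it presents the filler.
\item With probability $n/(2R)$ it presents $p(z_t)$ with label $+1$.
\item With probability $n/(2R)$ it presents $p(z'_t)$ with label $-1$, where the \emph{decoy} $z_t'$ is drawn afresh from the conditional distribution of $z_t$ given $Y_t$.
\end{itemize}
Here $Y_t$ consists of the secrets, examples and hypotheses of the earlier stages, together with the hypotheses, coins and decoys of the first $t-1$ rounds of this stage. Rounds of the last two kinds are \emph{tests}. We call this process the \emph{free} version of the stage.

The labels of the free version may disagree with $w$, so we add two checks, which are made just before a test $p(u)$ is presented.
\begin{enumerate}
\item A sample must have $\ip u\mu\ge k/4$, and a decoy must have $\ip u\mu\le k/12$. Otherwise the adversary presents fillers for the rest of the stage.
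\item The sum $\mu'$ of the later secrets of the same level must have $|\ip u{\mu'}|\le k/48$. Otherwise the adversary presents fillers forever.
\end{enumerate}
The conditional distributions that define the decoys of a stage always refer to one reference process. In that process the earlier stages are played with the first check only, and the current stage is played in its free version. This defines the distributions recursively; on histories of probability zero they are arbitrary. After the last stage the adversary presents fillers.

\begin{lemma}\label{lem:labels}
With both checks, every presented example is labeled correctly and has $|\ip wu-\theta|\ge1$.
\end{lemma}

\begin{proof}
This is clear for the filler. For a test, $\ip wu-\theta$ differs by less than $1$ from
\[
\kappa^s\Bigl(\ip u\mu-\frac k6+\ip u{\mu'}+\sum_{s'<s}\sum_i\kappa^{s'-s}\ip u{\mu_{s',i}}\Bigr).
\]
The difference $\ip u\mu-k/6$ has the sign of the label, and absolute value at least $k/12$. The next term is at most $k/48$ in absolute value, and the double sum is at most $2mk/\kappa\le k/48$ in absolute value. The lemma follows, since $k/24\ge2$.
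\end{proof}

\subsection{Analysis of one stage}

The next two lemmas refer to the reference process of a stage. In it, $\mu$ is independent of the earlier stages, and it affects the current stage only through the samples.

\begin{lemma}\label{lem:mistakes}
The expected number of mistakes on the tests of the free version is at least $n/4$.
\end{lemma}

\begin{proof}
Let $I_t=I(\mu;h_t\mid Y_t)$ be the conditional mutual information. The coordinatewise sums of $z_1,\dots,z_R$ are a sufficient statistic for $\mu$, and they take at most $(R+1)^k$ values. By the chain rule and the data processing inequality,
\[
\sum_{t=1}^RI_t\le I(\mu;z_1,\dots,z_R)\le k\ln(R+1)\le R/2 .
\]
Imagine that a decoy is drawn in every round, whether or not it is used. The Kullback--Leibler divergence between the distributions of $(Y_t,h_t,z_t)$ and $(Y_t,h_t,z'_t)$ is $I(z_t;h_t\mid Y_t)$. This is at most $I_t$, because $z_t$ and $h_t$ are independent given $\mu$ and $Y_t$. By Pinsker's inequality,
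\[
\Pr[h_t(p(z_t))=-1]+\Pr[h_t(p(z'_t))=+1]\ge1-\sqrt{I_t/2}.
\]
The coin of round $t$ is independent of these events. By the concavity of the square root, the expected number of mistakes on tests is at least $\frac n{2R}\sum_t(1-\sqrt{I_t/2})\ge n/4$.
\end{proof}

Privacy enters only in the next lemma.

\begin{lemma}\label{lem:check}
With probability at least $127/128$, all the tests of the free version pass the first check.
\end{lemma}

\begin{proof}
The inner product $\ip{z_t}\mu$ is a sum of $k$ independent variables in $[-1,1]$ with mean $1/3$. By Hoeffding's inequality, some sample fails the check with probability at most $Re^{-k/288}$.

Let $\mathcal L$ consist of the zero vector and the presented decoys. Let $v\in\mathcal L$ maximize $\ip v{z_0}$; this is the only use of $z_0$. Put $\xi=\max_{u\in\mathcal L}|\ip u{z_0-\mu}|$. Given $\mu$, the sample $z_0$ is independent of $\mathcal L$. By Hoeffding's lemma, $\E\xi\le\nu:=\sqrt{2k\ln(2R)}$. Moreover,
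\begin{equation}\label{eq:max}
0\le\max_{u\in\mathcal L}\ip u\mu\le\ip v\mu+2\xi .
\end{equation}

The vector $v$ is a randomized function of $z_0,\dots,z_R$, so it satisfies the fingerprinting identity (see~\cite{DSSUV})
\begin{equation}\label{eq:fp}
2\,\E\ip v\mu=\sum_{t=0}^R\E\ip v{z_t-\mu}.
\end{equation}
To verify it, fix a coordinate $a$ and let $f(\mu)=\E[v_a\mid\mu]$. Differentiation gives $\E[v_a\sum_t(z_{t,a}-\mu_a)\mid\mu]=(1-\mu_a^2)\,\partial f/\partial\mu_a$. Integration by parts shows that the mean of the right-hand side is $2\,\E[\mu_af(\mu)]$.

The term $t=0$ of~\eqref{eq:fp} is at most $\nu$. For $t\ge1$, condition on all the coins. The term vanishes unless $z_t$ is presented. If it is, let $v'$ be the vector obtained when the adversary presents an independent copy of $z_t$ instead. Put $U=\ip v{z_t-\mu}$ and $U'=\ip{v'}{z_t-\mu}$. Given $\mu$, the vector $v'$ is independent of $z_t$. So $\E U'=0$ and $\E U'^2\le k$, and the positive and negative parts of $U'$ satisfy $\E U'_+=\E U'_-\le\sqrt k/2$.

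Once $\mu$, the samples and the copy are fixed, $v$ and $v'$ are the same function of the adversary's view in the two worlds of Definition~\ref{def:dp}. Integrating the privacy inequality over the range $[0,2k]$, we get
\[
\E U_+\le e^\eps\,\E U'_++2k\delta,\qquad \E U_-\ge e^{-\eps}\,\E U'_--2k\delta .
\]
Hence $\E U\le\sinh(\eps)\sqrt k+4k\delta\le6\eps\sqrt k$.

The expected number of presented samples is $n/2$. So~\eqref{eq:fp} gives $2\,\E\ip v\mu\le3\cdot2^{-12}k+\nu$. By~\eqref{eq:max} and Markov's inequality, some decoy fails the check with probability at most $18\cdot2^{-12}+30\nu/k$. For small $c$, the two failure probabilities sum to at most $1/128$.
\end{proof}

\subsection{Completing the proof}

The number of tests in the free version is binomial with mean $n\ge1$, so its second moment is at most $2n^2$. By Lemma~\ref{lem:check} and the Cauchy--Schwarz inequality, the first check suppresses at most $\sqrt{2n^2/128}=n/8$ tests in expectation. By Lemma~\ref{lem:mistakes}, the adversary that uses only the first check forces at least $Smn/8$ mistakes in expectation.

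For that adversary, the vector $u$ of a test is independent of the later secrets. If $m=1$ the second check is vacuous. Otherwise, by Hoeffding's inequality, a given round fails it with probability at most $2e^{-k/(4608m)}\le1/(16SkR^2)$. There are $SmR\le SkR$ rounds, so the second check ever fails with probability at most $1/(16R)$. Adding it therefore costs at most $Sm/16$ mistakes in expectation. The adversary with both checks forces at least
\begin{equation}\label{eq:total}
\frac{Smn}{16}=\Omega\Bigl(\frac{S\,k^{3/2}}{\eps\log(Sk/\eps)}\Bigr)
\end{equation}
mistakes in expectation, within $2Sk^3/\eps$ rounds. By averaging, the same holds for some fixed value of the secrets, and thus for a fixed target.

It remains to realize the examples $(u,\theta)$ in our two settings.

\paragraph*{The grid.}
Take $k=\lfloor d/2\rfloor$ and $S=\lfloor(d-k)\ln(2X+1)/\ln\kappa\rfloor-2=\Theta(d\log X/\log d)$. Then $2\kappa^{S+1}+1\le(2X+1)^{d-k}$. So every admissible $\theta$ can be written as $\sum_{a=1}^{d-k}\theta_a(2X+1)^{a-1}$, with digits $\theta_a\in\{-X,\dots,X\}$. Represent $(u,\theta)$ by the point $(u,\theta_1,\dots,\theta_{d-k})\in G$. The quantity $\ip wu-\theta$ is a linear function of this point, so the labels are those of a halfspace. Now~\eqref{eq:total} gives (i).

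\paragraph*{The margin version.}
Take $k=d-1$ and $S=\lfloor\ln(1/\rho)/\ln\kappa\rfloor-2=\Theta(\log(1/\rho)/\log d)$. Represent $(u,\theta)$ by $(u,\theta\kappa^{-S-1})$, and take the target $(w,-\kappa^{S+1})$. These vectors have norms at most $\sqrt d$ and $2\kappa^{S+1}$. By Lemma~\ref{lem:labels}, the margin is at least $\kappa^{-S-2}\ge\rho$. Now~\eqref{eq:total} gives (ii), and the proof of Theorem~\ref{thm:lower} is complete. \qed

\section{Conclusions}

When the examples can react to the published hypotheses, privacy multiplies the number of mistakes needed to learn a fixed halfspace by $\widetilde\Theta(\sqrt d/\eps)$, and a polynomial-time learner attains this bound.

Two neighboring models are not settled by our results. If the target may be chosen at the end, the optimal mistake bound on the grid lies between $\widetilde\Omega(d^{5/2}\log X/\eps)$ and $\tO(d^3\log X/\eps)$. If the adversary is oblivious, our upper bound applies but our lower bound does not, and we do not know whether $\tO(d^2\log X/\eps)$ mistakes suffice.

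\end{document}
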